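\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Ind}{\mathrm{Ind}}
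\newcommand{\diag}{\mathrm{diag}}
\newcommand{\half}{\tfrac12}

\title{\textsc{$p$-adic Theta Lifts and a rank zero converse theorem for elliptic curves over imaginary quadratic fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the rank zero $p$-converse theorem for modular elliptic curves $E$ over an imaginary quadratic field $\K$ that are not $\Q$-curves, for $p$ in a set of density one among the primes split in $\K$. In particular, if $E(\K)$ and the Tate--Shafarevich group of $E/\K$ are finite, then $L(E/\K,1)\neq 0$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview and relationship with earlier work}

In this paper, we show that if an elliptic curve $E$ over an imaginary quadratic field $\K$ has finite $p^\infty$-Selmer group for a suitable prime $p$, then $L(E/\K,1)\ne0$, as the Birch and Swinnerton-Dyer conjecture predicts. We assume that $E$ is modular and is not a $\Q$-curve. There is no condition on $\K$, on the conductor, or on the root number.

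Over $\Q$, results of this kind follow from the main conjecture of Skinner and Urban \cite{SU14}, which Wan extended to totally real fields \cite{Wan15}. A proof for all curves over $\Q$ and all primes was recently announced in \cite{OA1}; see also \cite{BT}. In higher rank, the vanishing of a central value was shown to produce Selmer classes in \cite{BC,SU06,Wan19}. These results need some twist of the Galois representation to be conjugate self-dual, and for $V_pE$ this fails unless $E$ is a $\Q$-curve. The closest result that we know for the remaining curves goes in the opposite direction. Loeffler and Zerbes \cite{LZ} deduce the finiteness of the Selmer group from $L(E/\K,1)\neq0$, assuming that the $\GSp_4$ eigenvariety is smooth at the point attached to $\mathrm{Res}_{\K/\Q}E$. We also deform this abelian surface, but we need no smoothness hypothesis.

The proof has three parts. We first approximate $V_pE\oplus V_pE^c$ by the Galois representations of cuspidal representations $\Pi_m$ of $\GL_4/\K$ of regular weight. These descend to a definite unitary group, and their theta lifts to $U(3,3)$ converge to an ordinary $p$-adic form $\Theta$ of non-classical weight. The main point is that $\Theta\neq0$ (Theorem \ref{nonvanishing}). Next, we show that $\Theta$ cannot be cuspidal if the Selmer group is finite. Its constant term then bounds the ratios $L(\half,\Pi_m\otimes\chi)/L(\half,\Pi_m)$ $p$-adically, for ring class characters $\chi$ (Theorem \ref{ratio}). Finally, we express the same ratios through Fourier coefficients of Siegel modular forms. In this form they can be followed to weight two, where we choose $\chi$ with $L(E/\K,\chi,1)\ne0$.

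Several of the techniques have earlier sources. Selmer classes are obtained from non-tempered forms on unitary groups by Ribet's method in \cite{BC,SU06,Her}. A $p$-adic limit of theta lifts from a definite $U(2)$, with constant term controlled by the Rallis formula, appears in \cite{OA1}. Test functions at $p$ built from minors are used to interpolate highest weight vectors in \cite{EW,EHLS}, and Lemma \ref{gamma} follows the use of the Godement--Jacquet functional equation in \cite{EHLS}. Mundy \cite{Mun} controls ramification in families through Jacquet modules, as we do in Proposition \ref{noncuspidal}. The last step of the proof of Theorem \ref{nonvanishing} is Vatsal's argument \cite{Vat}. Bessel periods are interpolated $p$-adically in \cite{HY}, and Asai $L$-values are obtained by restricting Bianchi forms to modular curves in \cite{Gha}.

\subsection{Organization of the paper}

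Section \ref{background} collects the facts that we quote about automorphic representations and $p$-adic forms. In Section \ref{formulas}, we write ratios of central values in terms of theta lifts and in terms of Bessel periods. Section \ref{local} contains the choice of local data and the local computations. In Section \ref{global}, we construct $\chi$, the sequence $\Pi_m$ and the form $\Theta$, and we prove the main theorem.

\subsection{Conventions and statement of the main theorem}

Let $\K=\Q(\sqrt{-D})\subset\C$, with $D$ squarefree, and let $c$ be complex conjugation. An elliptic curve $E/\K$ is a \emph{$\Q$-curve} if it is isogenous to $E^c$ over $\overline\Q$; this includes all CM curves. We call $E$ \emph{modular} if there is a cuspidal representation $\tau$ of $\mathrm{PGL}_2(\A_\K)$ of weight two whose local parameters agree with those of $E$ at every place. Then $\tau$ is tempered and $L(E/\K,1)=L(\half,\tau)$. We put $\Pi=\tau\boxplus\tau^c$.

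A \emph{split ring class character} is a finite order character $\chi$ of $\A_\K^\times/\K^\times\A^\times$ which is trivial on $\K_q^\times$ for every prime $q$ that does not split in $\K$. We write $\chi(z)=\tilde\chi(z/z^c)$, and we regard $\tilde\chi$ as a character of any unitary group through the determinant.

Let $p=\p\bar\p$ be a split prime of good reduction. We identify $\C$ with $\overline\Q_p$ in a way that induces $\p$. Limits and bounds for sequences indexed by $m$ are $p$-adic. We write $\cO$ for the ring of integers of a finite extension of $\Q_p$, enlarged when necessary. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$ and corresponds to $|\cdot|$. The Galois representation attached to a unitary $\Pi'$ is the one matching $\Pi'\otimes|\cdot|^{1/2}$. Put
$$V=V_p(\mathrm{Res}_{\K/\Q}E),\qquad\text{so that}\qquad V|_{G_\K}=V_pE\oplus V_pE^c .$$
The letter $S$ denotes a finite set of primes containing $2$ and the primes below those where $\K$ or $E$ ramifies. It never contains $p$.

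\subsubsection{The main theorem}

Let $a,a'$ be the traces of Frobenius of $E$ at $\p,\bar\p$. Consider the condition
\begin{equation}\label{generic}
aa'(a-a')(aa'-1)(a^2-1)(a'^2-1)\not\equiv0\pmod p .
\end{equation}
When it holds, $E$ is ordinary at $\p$ and $\bar\p$, and we denote the two unit roots by $\alpha,\alpha'$.

\begin{theorem}\label{main}
Let $E$ be a modular elliptic curve over an imaginary quadratic field $\K$, and suppose that $E$ is not a $\Q$-curve. There is a constant $p_0$, depending on $E$, for which the following hold.
\begin{itemize}
\item[(i)] Let $p>p_0$ be a split prime satisfying \eqref{generic}. If $\Sel_{p^\infty}(E/\K)$ is finite, then $L(E/\K,1)\neq0$.
\item[(ii)] The primes in (i) have density one among the primes split in $\K$.
\item[(iii)] If $E(\K)$ and the Tate--Shafarevich group of $E/\K$ are finite, then $L(E/\K,1)\ne0$.
\end{itemize}
\end{theorem}

\begin{remark}
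Every elliptic curve over $\K$ without CM is modular when $X_0(15)(\K)$ is finite \cite{CN}, for example when $D=1,2,3,5$. Modularity over every imaginary quadratic field has been announced in \cite{OA2}.
\end{remark}

\begin{remark}
We use the endoscopic classification \cite{Art,Mok15,KMSW}. Its remaining inputs are supplied by the preprints \cite{AGIKMS,HD}. We make no claim about non-split primes, Selmer corank one, or the leading term.
\end{remark}

\section{Background}\label{background}

\subsection{Groups and automorphic representations}

Let $W=\K^4$ with the Hermitian form $x^*y$, and let $G=U(W)$. Then $G(\mathbb R)$ is compact, and $W$ is split at every finite prime. Let $H_n$ be the quasi-split group $U(n,n)$, and let $m(A)$, for $A\in\GL_n(\K)$, denote the elements of its Siegel Levi subgroup. We use the following facts.
\begin{itemize}
\item[(A1)] For each of $\PGSp_4$, $G$ and $H_2$, a cuspidal representation of $\GL_4$ of the appropriate self-dual type (and of regular weight, in the case of $G$) defines a global packet. Every member occurs with multiplicity one in the discrete spectrum, and the members exhaust their near equivalence class. Multiplicity one also holds for definite unitary groups in two variables \cite{Art,Mok15,KMSW}.
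\item[(A2)] Regular algebraic conjugate self-dual cuspidal representations are tempered, and their Galois representations satisfy local-global compatibility at all places \cite{Car}. By \cite{Mok15}, the same holds for holomorphic cuspidal representations of $H_3$ of sufficiently regular weight.
\end{itemize}

\begin{definition}
Assume \eqref{generic}. An \emph{approximating sequence} is a sequence of cuspidal representations $\Pi_m$ of $\GL_4(\A_\K)$, unramified outside $S$ and obtained by base change from representations of symplectic type over $\Q$, with these properties:
\begin{itemize}
\item[(a)] their Galois representations $V_m:G_\Q\to\GSp_4(\cO)$ converge to $V$;
\item[(b)] $V_m$ has Hodge--Tate weights $k_m-1,1,0,2-k_m$, where $k_m\to\infty$ in $\mathbb R$ and $k_m\to2$ in $\Z_p\times\Z/(p-1)$;
\item[(c)] the Satake parameters at $p$ are $(\alpha_mp^{3/2-k_m})^{\pm1}$ and $(\alpha_m'p^{-1/2})^{\pm1}$, with $\alpha_m\to\alpha$ and $\alpha'_m\to\alpha'$.
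\end{itemize}
\end{definition}

Let $s_m$ be a Satake parameter of $\Pi_m$ at a place $v$ outside $S$, possibly above $p$. Every limit point of $s_m\mathrm Nv^{-1/2}$ is $0$, $\infty$, or a Weil number of weight $-1$. Hence for each root of unity $\zeta$,
\begin{equation}\label{euler}
\frac{1-\zeta s_m\mathrm Nv^{-1/2}}{1-s_m\mathrm Nv^{-1/2}}\quad\text{and its inverse are bounded.}
\end{equation}

\subsection{$p$-adic forms on the definite group}\label{definite}

Identify $G(\Q_p)$ with $\GL_4(\Q_p)$ by means of $\p$. Let $B$ be its upper triangular subgroup, let $B_0=B\cap\GL_4(\Z_p)$, and let $N_0\subset B_0$ be the unipotent subgroup. A function $F$ on a space with a right action of $B$ has \emph{weight $j$} if $F(gb)=(b_{11}/b_{44})^jF(g)$ for $b\in B_0$. For $t=\diag(p^{a_1},\dots,p^{a_4})$ with $a_1\ge\dots\ge a_4$, put
$$U_tF(g)=\sum_{n\in N_0/tN_0t^{-1}}F(gnt).$$
For a compact open $K\subset G(\A_f^p)$, let $C_j(K)$ be the module of continuous $\cO$-valued functions of weight $j$ on $G(\Q)\backslash G(\A_f)/K$. Its ordinary part is finite free over $\cO$. For $j\geq0$ the ordinary part consists of classical forms of Iwahori level and highest weight $(j,0,0,-j)$ \cite[\S2]{Ger}.

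An \emph{ordinary functional} of weight $j$ is a bounded linear form $\lambda$ on $C_j(K)$ such that $\lambda\circ U_t=\mu(t)\lambda$ with $\mu(t)\in\cO^\times$. We extend $\mu$ to a character of $B$ equal to $(b_{11}/b_{44})^j$ on $B_0$. Averaging over $K$ extends $\lambda$ to smaller levels. The ordinary functionals with given $\mu$ then form an admissible representation of $G(\A_f^p)$.

Let $\pi_m$ be a member of the packet of $\Pi_m$ on $G$, and put $j_m=k_m-3$. By (c), $\bar\pi_m$ is ordinary. Hence there are ordinary functionals $\lambda_m$ of weight $j_m$ \emph{belonging to $\pi_m$}. By this we mean that, on locally algebraic vectors, $\lambda_m$ is the projection to $\bar\pi_m$ followed by $f^p\otimes\ell$, where $f^p\in\pi^p_{m,f}$ and $\ell$ is a $B$-eigenfunctional on $\bar\pi_{m,p}$. Their character satisfies
\begin{equation}\label{mu}
\mu_m(p\cdot1_4)=1,\qquad \mu_m(\diag(p,p,1,1))=\alpha_m\alpha_m'.
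\end{equation}

\subsection{$p$-adic forms on $U(3,3)$}

We follow \cite{Hid02}, \cite[Chapter 8]{Hid04} and \cite[\S\S6--7]{SU14}. A $p$-adic modular form $F$ on $H_3$ is determined by its $q$-expansion coefficients $a_\beta(F;h,A)$. Here $\beta$ is a semi-definite Hermitian matrix, $h\in H_3(\A_f^p)$, and $A\in\GL_3(\K_p)=\GL_3(\Q_p)^2$. The cusps of the Igusa tower correspond to $A\in\GL_3(\Z_p)^2$, and the remaining values are defined by
$$a_{\gamma^*\beta\gamma}(F;h,A)=a_\beta(F;m(\gamma)h,\gamma A),\qquad\gamma\in\GL_3(\K).$$
The weight $(\kappa_1,\kappa_2,\kappa_3;\kappa_1',\kappa_2',\kappa_3')$ is the character by which the upper triangular subgroup of $\GL_3(\Z_p)^2$ acts through $A$. Let $t$ be a pair of matrices of the form $\diag(p^{a_1},p^{a_2},p^{a_3})$ with $a_1\ge a_2\ge a_3\ge0$. Then
\begin{equation}\label{Ut}
a_\beta(U_tF;h,A)=\mathbf 1[A^*\beta A\text{ is integral}]\sum_{n\in N_3/tN_3t^{-1}}a_\beta(F;h,Ant),
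\end{equation}
where $N_3\subset\GL_3(\Z_p)^2$ is the upper unipotent subgroup. We call $U_{(p,1)}$ and $U_{(1,p)}$ the Siegel operators. We use the following facts.
\begin{itemize}
\item[(H1)] At a fixed tame level, a uniform limit of $q$-expansions of $p$-adic forms is the $q$-expansion of a $p$-adic form. A form is cuspidal if and only if its coefficients vanish for all singular $\beta$.
\item[(H2)] Ordinary cusp forms of all $p$-adic weights are controlled by a finite projective module over the weight algebra. Classical cusp forms of Iwahori level and sufficiently regular weight are Zariski dense in every component of a commutative Hecke algebra acting faithfully on it.
\item[(H3)] At each place above $p$, the Galois representation of such a classical form has a three-dimensional subrepresentation. Its determinant is $\epsilon^{\kappa_1+\kappa_2+\kappa_3-3}$, or the same expression in $\kappa'$, times an unramified character. The value of this character at Frobenius is the eigenvalue of a Siegel operator or its inverse, according to the normalization.
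\end{itemize}

\subsection{A consequence of Ratner's theorem}

We use the following statement from \cite{Vat}, \cite[\S2]{CV}.
\begin{itemize}
\item[(R)] If $\Gamma_1,\dots,\Gamma_r$ are pairwise incommensurable cocompact lattices in $\SL_2(\Q_p)$, then the diagonal subgroup has dense image in $\prod_i\Gamma_i\backslash\SL_2(\Q_p)$.
\end{itemize}

\section{Theta Lifts and Period Formulas}\label{formulas}

Throughout, $d=\diag(1,1,-1,-1)$.

\subsection{Theta lifts}

Let $\omega$ be the Weil representation of $G\times H_n$ on $\cS(W^n)$, with trivial splitting characters. Thus $\omega(g,m(A))\Phi(x)=|\det A|_\K^2\,\Phi(g^{-1}xA)$. Put
$$\theta_n(f,\Phi)(h)=\int_{G(\Q)\backslash G(\A)}\sum_{x\in W^n}\omega(g,h)\Phi(x)f(g)\,dg .$$
We also write $\theta_n$ for the irreducible local lift. Howe duality, including uniqueness of the local maps, holds by \cite{GT,Min}.

Let $q$ be split and $n=2$. A partial Fourier transform identifies $\omega_q$ with $\cS(M_4(\Q_q))$, where the two copies of $\GL_4(\Q_q)$ act by unitary translation. For tempered $\pi_q$, the local theta map of $\pi_q\tilde\chi$ is the convergent Godement--Jacquet integral
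$$Z_q(\Phi,\chi)f=\int_{\GL_4(\Q_q)}\Phi(M)|\det M|^2\,\tilde\chi(M)^{-1}\pi_q(M^{-1})f\,d^\times M .$$
We call $\Phi$ \emph{elementary} if, in this model, it is the characteristic function of a coset $K_qg_0\subset\GL_4(\Q_q)$ with $\tilde\chi(K_q)=1$. In that case $Z_q(\Phi,\chi)=\tilde\chi(g_0)^{-1}Z_q(\Phi,1)$.

\begin{proposition}\label{rallis}
Let $\pi$ be in the packet of $\Pi_m$ on $G$, and suppose that its lift to $H_2$ is nonzero. Let $\chi$ be a split ring class character, and let $\Sigma\supset S$ be a finite set of primes outside which $\pi$ and $\chi$ are unramified. There is a number $r^\Sigma(\pi,\chi)$ with the following properties.
\begin{itemize}
\item[(i)] Suppose $f$ and $\Phi=\otimes\Phi_v$ are unramified outside $\Sigma$, and that $Z_q(\Phi_q,\chi)f=c_qZ_q(\Phi_q,1)f$ for each split $q\in\Sigma$. Then
$$\theta_2(f\tilde\chi,\Phi)=r^\Sigma(\pi,\chi)\prod_qc_q\cdot\theta_2(f,\Phi)\,\tilde\chi^{\pm1},$$
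where the sign depends only on conventions.
\item[(ii)] $L^\Sigma(\half,\Pi_m)\neq0$, and $r^\Sigma(\pi,\chi)\,r^\Sigma(\bar\pi,\chi^{-1})=L^\Sigma(\half,\Pi_m\otimes\chi)/L^\Sigma(\half,\Pi_m)$.
\end{itemize}
\end{proposition}

\begin{proof}
The lifts of $\pi$ and $\pi\tilde\chi$ are cuspidal, since an earlier occurrence in the tower would make their unramified components non-tempered. At every place $\theta_2(\pi_v\tilde\chi)=\theta_2(\pi_v)\tilde\chi^{\pm1}$, because $\chi$ is trivial at the non-split places. By (A1), the second lift, after untwisting, lies in the space of the first. Each of the two maps is a constant times the product of the local maps, normalized to preserve spherical vectors outside $\Sigma$. The ratio of the two constants satisfies (i).

The Rallis inner product formula \cite{GQT,Yam} gives
$$\|\theta_2(f\tilde\chi,\Phi)\|^2=C\,L^\Sigma(\half,\Pi_m\otimes\chi)\int_{G(\Q_{\Sigma\cup\infty})}\langle\omega(g)\Phi,\Phi\rangle\langle gf,f\rangle\tilde\chi(g)\,dg,$$
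with $C\ne0$ independent of $\chi$. (Since $\Pi_m\simeq\Pi_m^c$, inverting $\chi$ does not change the $L$-value.) Choose data with $\theta_2(f,\Phi)\neq0$ such that $\Phi_q$ is elementary with $g_0=1$ at every split $q\in\Sigma$. The integral is then independent of $\chi$. So $L^\Sigma(\half,\Pi_m)\ne0$, and $|r^\Sigma(\pi,\chi)|^2$ is the ratio in (ii). Finally,
$$\overline{\theta_2(f,\Phi)(h)}=\theta_2(\bar f,\bar\Phi)(dhd^{-1}),$$
and $\bar\Phi_q$ is elementary with $g_0=d$. Hence $\overline{r^\Sigma(\pi,\chi)}=r^\Sigma(\bar\pi,\chi^{-1})$.
\end{proof}

\subsection{Bessel periods}\label{bessel}

Let $N$ be the unipotent radical of the Siegel parabolic of $\PGSp_4$, and let $\psi$ be its character attached to $\diag(1,D)$. The connected stabilizer of $\psi$ in the Levi subgroup is the torus $\K^\times/\Q^\times$. Let $\cB_\chi(F)$ be the period of a cusp form $F$ against $\chi^{-1}\psi^{-1}$. If $F$ is holomorphic of scalar weight $k$, then $\cB_\chi(F)$ is a nonzero constant depending on $k$ times a finite $\chi^{-1}$-weighted sum of $q$-expansion coefficients. We normalize it to be this sum.

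For a tempered local representation with invariant bilinear form $\langle\,,\rangle$, put
$$I_{q,\chi}(v,v')=\int_{\K_q^\times/\Q_q^\times}\int^{\mathrm{st}}_{N(\Q_q)}\langle ntv,v'\rangle\,\psi(n)^{-1}\chi(t)^{-1}\,dn\,dt .$$
The inner integral is the common value of the integrals over all sufficiently large compact open subgroups. There is an analogous form $I_\infty$.

Let $F,F'$ lie in a tempered cuspidal representation whose transfer to $\GL_4/\K$ is $\Pi'$. Suppose that $F$, $F'$ and $\chi$ are unramified outside $S$. The theorem of Furusawa and Morimoto \cite[Theorem 1.2]{FM}, in bilinear form, states that
\begin{equation}\label{FM}
\cB_\chi(F)\,\cB_{\chi^{-1}}(F')=C\,L^S(\half,\Pi'\otimes\chi)\,\Big(I_\infty\otimes\bigotimes_{q\in S}I_{q,\chi}\Big)(F,dF'),
\end{equation}
with $C\neq0$ independent of $\chi$. Translation by $d$ appears because it replaces $\psi$ by $\psi^{-1}$.

By \cite{PT,Wal}, $I_{q,\chi}$ is nonzero on at most one member of a tempered local packet. For split $q$ this is the generic member. For non-split $q$ and $\chi_q=1$, such a member exists if and only if the parameter $\phi$ satisfies $\varepsilon(\phi)\varepsilon(\phi\otimes\eta)=1$, where $\eta$ is the quadratic character of $\K_q$.

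Suppose that $F$ is holomorphic of weight $k$ and spherical at $p$, with distinct Hecke roots $\alpha_1,\dots,\alpha_4$. Let $F^{\alpha_1}$ be its component in the $\alpha_1$-eigenspace of the operator $U_p:a(\beta)\mapsto a(p\beta)$. For $\chi$ unramified at $p$, the formula of Andrianov and Sugano \cite{Sug} is
$$\sum_{n\ge0}\cB_\chi(U_p^nF)X^n=\frac{(1-\chi(\p)p^{k-2}X)(1-\chi(\bar\p)p^{k-2}X)}{\prod_i(1-\alpha_iX)}\,\cB_\chi(F).$$
Taking partial fractions gives
\begin{equation}\label{stab}
\cB_\chi(F^{\alpha_1})=\frac{(1-\chi(\p)p^{k-2}/\alpha_1)(1-\chi(\bar\p)p^{k-2}/\alpha_1)}{\prod_{i\neq1}(1-\alpha_i/\alpha_1)}\,\cB_\chi(F).
\end{equation}

\section{Local Computations}\label{local}

\subsection{Bessel integrals at split primes}

\begin{lemma}\label{split}
Let $q$ be split, let $\chi$ be a unitary character of $\K_q^\times/\Q_q^\times$, and let $\pi_q$ be a generic tempered representation of $\PGSp_4(\Q_q)$. For every sufficiently small compact open subgroup $K_q$, there are Hecke operators $h,h'$ such that
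$$I_{q,\chi}(hv,h'v')=I_{q,1}(hv,h'v')$$
for all $K_q$-fixed vectors $v,v'$ in any tempered representation, and such that this form is nonzero on $\pi_q^{K_q}$.
\end{lemma}

\begin{proof}
We use the roots of $\mathrm{SO}_5$. Put $\sX=U_{e_1-e_2}$, $\sY=U_{e_2}$, $\sZ=U_{e_2-e_1}$ and $N'=U_{e_1}U_{e_1+e_2}$. After conjugation, $N=\sX N'$, the character $\psi$ is nontrivial only on $U_{e_1}$, and the torus is $\{e_1=1,\ e_2=t\}$. Extend $\psi|_{N'}$ to a generic character of the maximal unipotent subgroup $\sZ\sY N'$. Applying $\psi$ to commutators gives a perfect torus-invariant pairing between $\sX$ and $\sY$. We use dual measures on these groups. Write
$$[w,w']=\int_{N_1'}\langle nw,w'\rangle\psi(n)^{-1}dn$$
for a large compact open $N'_1\subset N'$. Its $U_{e_1+e_2}$-part is always chosen last, and as large as needed.

Given vectors $w,w'$, choose a compact open $\sY_0\subset\sY$ so large that $\sY_0^\perp$ fixes both. Put $\tilde w=\int_{\sY_0}yw\,dy$, and define $\tilde w'$ similarly. Let $\sY_-\subset\sY_+$ be the two groups $\sY_0$ and $t\sY_0t^{-1}$. For $x\in\sX$, moving an element of $\sY_-$ across $x$ shows that $[xt\tilde w,\tilde w']=0$ unless $x\in\sY_-^\perp$. Such an $x$ can be moved across the integral over $\sY_-$, and it fixes the vector $tw$ or $w'$ behind that integral. Hence
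\begin{equation}\label{exchange}
\int^{\mathrm{st}}_N\langle nt\tilde w,\tilde w'\rangle\psi(n)^{-1}dn=|t|^{-1}\int_{\sY_+}[ytw,w']\,dy .
\end{equation}
If $y\notin\sY_+$, then $[ytw,w']=0$. To see this, conjugate by an element of $\sY_+^\perp$ of least size that pairs nontrivially with $y$; it fixes both vectors. So we may replace $\sY_+$ in \eqref{exchange} by any larger compact subgroup $\sY_1$, without enlarging the $U_{e_1}$-part of $N_1'$.

Now let $\sZ_0\subset\sZ$ be a large compact open subgroup, and take
$$w=\int_{\sZ_0}\psi(z)^{-1}zv\,dz,\qquad w'=\int_{\sZ_0}\psi(z)zv'\,dz,\qquad hv=\tilde w,\qquad h'v'=\tilde w'.$$
One $\sY_0$ works for all $K_q$-fixed $v,v'$. We can choose $\sY_1N_1'$ to be normalized by $\sZ_0$. Then \eqref{exchange} vanishes unless $t$ preserves $\psi$ on $\sZ_0\cap t\sZ_0t^{-1}$. For large $\sZ_0$, this confines $t$ to a small subgroup of $K_q\cap\ker\chi$, which proves the equality.

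For such $t$ we have $tw=w$. So $I_{q,1}(hv,h'v')$ is a positive multiple of the stable integral of $\langle uv,v'\rangle\psi(u)^{-1}$ over $\sZ\sY N'$. This Whittaker pairing is nonzero on a generic tempered representation \cite[\S2]{LM}, \cite{Wal}.
\end{proof}

\subsection{Limits of local components}

Let $(\Pi_m)$ be an approximating sequence, and let $\pi_m$ be members of the packets on $G$ that are unramified outside $S$. Since $j_m\to-1$, we have $C_{j_m}(K)/p^n=C_{-1}(K)/p^n$ for $m$ large in terms of $n$. This gives a meaning to the convergence of functionals.

\begin{lemma}\label{limit}
After passing to a subsequence, there are ordinary functionals $\lambda_m$ belonging to $\pi_m$ that converge to a nonzero ordinary functional $\lambda$ of weight $-1$. For every $q\neq p$, each irreducible subquotient of the representation of $G(\Q_q)$ generated by $\lambda$ is tempered, with the parameter of $\Pi_q$.
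\end{lemma}

\begin{proof}
The conductors of the $V_m$ at $q$ are bounded. So we may assume that $\pi_{m,q}\subset\Ind(\delta\otimes\xi_m)$, with $\delta$ a fixed discrete series representation of a Levi subgroup and $\xi_m$ unramified. In particular, the $\pi_m$ have a common level $K$. Take $\lambda_m$ of norm one. The ordinary part of $C_{-1}(K)/p^n$ is finite, so a subsequence converges to some $\lambda\ne0$.

The eigenvalues of Frobenius converge, so we may also assume that $\xi_m\to\xi$. The parameter of $\Ind(\delta\otimes\xi)$ has the same underlying Weil group representation as that of $\Pi_q$. By semicontinuity, its monodromy operator has at least the same rank. The parameter of $\Pi_q$ is pure, with weights in $\{-1,0,1\}$. Hence both monodromy operators are isomorphisms between the two extreme weight spaces, and the parameters agree. Thus $\xi$ is unitary, and all constituents of $\Ind(\delta\otimes\xi)$ lie in the packet of $\Pi_q$.

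Let $h$ be a Hecke operator of some level $K_q'$. Its characteristic polynomial on $\Ind(\delta\otimes\xi_m)^{K_q'}$ converges to its characteristic polynomial on $\Ind(\delta\otimes\xi)^{K_q'}$. The latter polynomial in $h$ therefore kills the $K'_q$-fixed vectors in the representation generated by $\lambda$. So the annihilator of $\Ind(\delta\otimes\xi)^{K_q'}$ acts on these vectors as a nil ideal, and it kills every simple subquotient.
\end{proof}

Let $T=U(\K e_4)\subset G$, where $e_1,\dots,e_4$ now denotes the standard basis of $W$.

\begin{lemma}\label{localtheta}
Let $\sigma$ be a tempered representation of $G(\Q_q)$ with the parameter of $\Pi_q$.
\begin{itemize}
\item[(i)] $\theta_2(\sigma)$ is nonzero and tempered, and $\theta_3(\sigma)$ embeds in the normalized induction of $|\cdot|^{-1/2}\otimes\theta_2(\sigma)$ from the Levi subgroup $\K_q^\times\times H_2(\Q_q)$.
\item[(ii)] If $q$ is not split, then $\sigma$ has a nonzero vector fixed by $T(\Q_q)$.
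\item[(iii)] If $q$ is split, then a nonzero $G(\Q_q)$-invariant form on $\sigma\otimes\cS(W_q^2)$ is nonzero for some elementary $\Phi$.
\end{itemize}
\end{lemma}

\begin{proof}
For split $q$, (i) is \cite{Min}. For non-split $q$, the parameter is the sum of a representation and its conjugate dual. Its root number for an additive character trivial on $\Q_q$ is therefore $1$. Both spaces are split, so $\theta_2(\sigma)$ is nonzero and tempered by \cite[\S4]{GI}. By \cite[Theorem 4.3]{AG}, $\theta_3(\sigma)$ is the Langlands quotient of the induction of $|\cdot|^{1/2}\otimes\theta_2(\sigma)$. This gives (i).

For (ii), a unitary representation of $H_2(\Q_q)$ without nondegenerate Fourier coefficients along the Siegel parabolic is a character or a twist of a theta lift from $U(1)$ \cite{Li}. None of these is tempered. So $\theta_2(\sigma)$ has such a coefficient, and it follows that $\sigma$ has a nonzero functional invariant under the unitary group of a nondegenerate plane. Every such plane represents $1$, so this group contains a conjugate of the compact group $T(\Q_q)$.

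For (iii), the elementary functions span $\cS(\GL_4(\Q_q))$. Suppose that $\sigma\otimes\cS(M_4)/\cS(\GL_4)$ had nonzero coinvariants. By Howe duality they would have $\theta_2(\sigma)$ as a quotient. The unique local theta map $Z_q(\cdot,1)$ would then vanish on $\cS(\GL_4)$, which it does not.
\end{proof}

\subsection{Computations at $p$}

\subsubsection{Coinvariants}

Let $\mu$ be the character of an ordinary functional of weight $j$. Let $\mathcal Z$ be a locally profinite space. For a compactly supported continuous function $\xi$ of weight $j$ on $\mathcal Z\times B$, put
$$\xi^\flat(y)=\sum_{b\in B/B_0}\xi(yb)\mu(b)^{-1}.$$
This function is \emph{$\mu$-equivariant}, meaning that $\xi^\flat(yb)=\mu(b)\xi^\flat(y)$ for $b\in B$. Every continuous $\mu$-equivariant function with compact support modulo $B$ is of the form $\xi^\flat$, for some $\xi$ of the same norm.

\begin{lemma}\label{flat}
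If $\xi^\flat=0$, then $\xi$ is a finite sum of functions $(U_t-\mu(t))\xi'$.
\end{lemma}

\begin{proof}
If $\xi$ is supported on $\mathcal Z\times bB_0$, then $U_t\xi$ is supported on $\mathcal Z\times bt^{-1}B_0$, and $(U_t\xi)^\flat=\mu(t)\xi^\flat$. A general $\xi$ is a finite sum of such pieces, with $b_i=n_is_i$, where $n_i$ is unipotent and $s_i$ is diagonal with $p$-power entries. Take $t_0$ so dominant that each $t_i=s_it_0$ is dominant and each $t_0n_it_0^{-1}$ lies in $N_0$. Then $b_it_i^{-1}B_0=t_0^{-1}B_0$. So, modulo the functions in the statement, $\xi$ is supported on $\mathcal Z\times t_0^{-1}B_0$. On such functions $\flat$ is injective.
\end{proof}

\subsubsection{The test function}

Write $x\in W_p^3$ as a pair $(X,Y)\in M_{4\times3}(\Q_p)\times M_{3\times4}(\Q_p)$. Then $x^*x=YX$, $gx=(gX,Yg^{-1})$, and $xA=(XA_1,{}^t\!A_2Y)$. Let $X_t,X_b$ be the top and bottom two rows of $X$, and let $Y_l,Y_r$ be the left and right two columns of $Y$. Consider the four minors
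$$X_{41},\qquad\det(X_{ik})_{i=3,4;\,k=1,2},\qquad Y_{11},\qquad\det(Y_{ik})_{i,k=1,2}.$$
Let $\Phi_p^0$ be the characteristic function of the set of integral $x$ at which these minors are units, and put
$$\varphi_j(x)=(X_{41}Y_{11})^j\,\Phi^0_p(x).$$
This has weight $j$ for the right action $x\mapsto b^{-1}x$ of $B$.

On the open set where the four minors are nonzero, $B$ acts freely. Each orbit contains exactly one point with
\begin{equation}\label{normal}
X_t=\begin{pmatrix}0&0&*\\0&0&*\end{pmatrix},\qquad X_b=\begin{pmatrix}0&1&x_3\\1&x_1&x_2\end{pmatrix},\qquad {}^tY_l=\begin{pmatrix}1&y_1&y_2\\0&1&y_3\end{pmatrix}.
\end{equation}
So this set has the form $\mathcal Z\times B$. Let $\e$ be the $\mu$-equivariant function on it whose value at \eqref{normal} is $1$ if all $x_i,y_i$ lie in $\Z_p$, and $0$ otherwise. Extend $\e$ by zero. The $x_i$ and $y_i$ are the standard coordinates of the two flags in $\Q_p^3$ defined by $X_b$ and $Y_l$.

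\begin{lemma}\label{test}
We have $\varphi_j^\flat(x)=\mathbf 1[x^*x\text{ is integral}]\,\e(x)$. For $t$ as in \eqref{Ut}, there is a unit $u(t)$ such that
$$\e(xnt)=u(t)\,\mathbf 1_{n,t}(x)\,\e(x)\qquad(n\in N_3).$$
Here the $\mathbf 1_{n,t}$, for $n\in N_3/tN_3t^{-1}$, are the characteristic functions of a partition of $\{x_i,y_i\in\Z_p\}$, which becomes arbitrarily fine as $t$ becomes more dominant. If $\mu(p\cdot1_4)=1$, then $u(p,1)=u(1,p)=\mu(\diag(p,p,1,1))$.
\end{lemma}

\begin{proof}
Let $x$ be as in \eqref{normal}. If $\varphi_j(b^{-1}x)\neq0$, then the minors and the normalized entries force $b\in B_0$. So $\varphi_j^\flat(x)$ is $1$ if $x$ is integral, and $0$ otherwise. Suppose that the $x_i,y_i$ are integral. The first two columns of $YX=Y_lX_t+Y_rX_b$ are integral exactly when $Y_r$ is. Given this, the third column is integral exactly when $X_t$ is. This proves the first formula.

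The group $N_3$ preserves the minors and acts simply transitively on $\{x_i,y_i\in\Z_p\}$. The element $t$ multiplies each minor by a power of $p$, and it divides $x_1,x_2,x_3$ by $p^{a_1-a_2},p^{a_1-a_3},p^{a_2-a_3}$. It acts in the same way on the $y_i$. The remaining statements follow.
\end{proof}

\subsubsection{The zeta integral}

\begin{lemma}\label{gamma}
Let $A\in\GL_3(\Z_p)^2$, and define $\Phi_p\in\cS(W_p^2)$ by $\Phi_p(x')=\Phi_p^0((x',0)A)$. Let $f_p\in\pi_{m,p}$ be the Iwahori-fixed vector which agrees with $\ell$ on Iwahori-fixed vectors. If $\chi$ is unramified at $p$, then
$$Z_p(\Phi_p,\chi)f_p=c_{p,m}\,Z_p(\Phi_p,1)f_p,$$
where $c_{p,m}$ and $c_{p,m}^{-1}$ are bounded.
\end{lemma}

\begin{proof}
For $x'=(X,Y)$ we have $\Phi_p=\mathbf 1[X_t,Y_r\text{ integral}]\,\phi_1(X_b)\phi_2(Y_l)$, with $\phi_1,\phi_2$ supported on $\GL_2(\Z_p)$. Take the Fourier transform in $Y$. As $\hat\phi_2$ is $M_2(\Z_p)$-periodic, the result is supported on the matrices
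$$M=\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}0&C\\X_b&0\end{pmatrix}\begin{pmatrix}1&u'\\0&1\end{pmatrix},\qquad u,u'\in M_2(\Z_p),$$
where it equals $\phi_1(X_b)\hat\phi_2(C)$. In these coordinates $|\det M|^2d^\times M$ is proportional to $du\,du'\,d^\times X_b\,d^\times C$.

The function $\Phi_p$ is invariant under the Iwahori subgroup of $G(\Q_p)$. So pairing $Z_p(\Phi_p,\chi)f_p$ with $v\in\bar\pi_{m,p}$ gives the integral of $\Phi_p(M)|\det M|^2\tilde\chi(M)^{-1}\ell(Mv)$. The functional $\ell$ factors through the Jacquet module. Hence the integral is a finite sum of terms
$$\int_{\GL_2(\Q_p)}\hat\phi_2(C)\,|\det C|\,\tilde\chi(C)^{-1}F(C)\,d^\times C.$$
Here $F$ is a matrix coefficient, independent of $\chi$, of the principal series formed from two of the Satake characters $\chi_1,\chi_2$ of $\bar\pi_{m,p}$.

By the Godement--Jacquet functional equation, each term is $\prod_i\gamma(\half,\chi_i\tilde\chi^{-1})^{-1}$ times an integral of $\phi_2$ over $\GL_2(\Z_p)$. The latter is independent of $\chi$. Thus $c_{p,m}=\prod_i\gamma(\half,\chi_i)/\gamma(\half,\chi_i\tilde\chi^{-1})$, and \eqref{euler} applies.
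\end{proof}

\section{Global Computations}\label{global}

From now on, $E$ is as in Theorem \ref{main}.

\subsection{A nonvanishing twist}

\begin{proposition}\label{twist}
There is a split ring class character $\chi$ with $L(\half,\Pi\otimes\chi)\ne0$.
\end{proposition}

\begin{proof}
We have $L(\half,\Pi\otimes\chi)=|L(\half,\tau\otimes\chi)|^2$, so it suffices to treat $\tau$. Fix an additive character of $\A_\K/\K\A$ that is unramified outside $S$. A finite Whittaker function $\mathcal W=\otimes\mathcal W_q$ of $\tau$ defines a closed, rapidly decreasing $1$-form $\omega_{\mathcal W}$ on a Bianchi manifold. Let $\phi$ be its coefficient of $dy/y$. The archimedean Whittaker function of $\phi$ on the torus is $k(t)=|t|^2K_0(c_0|t|)$, with $c_0>0$ \cite{CW}. For $g\in\GL_2(\Q_q)$, put
$$b_q(g)=\int_{\Q_q^\times}\mathcal W_q(\diag(u,1)g)\,d^\times u .$$
This converges because $\tau$ is tempered, and it is left invariant under the Borel subgroup of $\GL_2(\Q_q)$. Let $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

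Since $\tau\not\simeq\tau^c$, there is a split prime $q_0$ at which the two components of $\tau$ differ. Add it to $S$. The functionals $b_{q_0}(1)$ and $b_{q_0}(w)$ on $\tau_{q_0}$ are linearly independent. Otherwise they would be invariant under two opposite Borel subgroups, and so under $\GL_2(\Q_{q_0})$, and the two components would agree. We make the following choices.
\begin{itemize}
\item At $q_0$, we require $b_{q_0}(1)=1$ and $b_{q_0}(w)=0$.
\item At the other split $q\in S$, we require $b_q(1)=1$.
\item At the non-split $q\in S$, we use the Kirillov model to arrange that $\int_{\Q_q^\times}\mathcal W_q(\diag(ut,1))\,d^\times u=1$ for all $t\in\K_q^\times$.
\item Outside $S$, we take spherical vectors.
\end{itemize}

The restriction of $\omega_{\mathcal W}$ to the adelic modular curve defines an interior cohomology class. Let $q_1\notin S$ be split. Then $q_1+1$ is not an eigenvalue of the Hecke operator $T_{q_1}$ of $\GL_2(\Q_{q_1})$ on interior cohomology. Choose a polynomial $P$ such that $P(T_{q_1})$ kills the class and $P(q_1+1)=1$. Replace $\mathcal W_{q_1}$ by $P(T_{q_1})\mathcal W_{q_1}$. This does not change $b_{q_1}$, which is a constant function. The restricted form is now $dh$, where $h(z,g)$ is bounded and has limits at the cusps.

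Let $\bar h(g)$ be the mean of $h$ on the component indexed by $g\in\GL_2(\A_f)$. Closed horocycles equidistribute. Integrating the constant term of $dh$ therefore gives
$$h(\infty,g)-\bar h(g)=\lim_{\delta\to0}\int_\delta^\infty\sum_{\xi\in\Q^\times}\mathcal W(\diag(\xi,1)g)\,k(\xi y)\,\frac{dy}y .$$
Average this over $\diag(\hat\Z^\times,1)g$, insert a factor $y^s$, and let $s\to0^+$. For $s>0$ the integral unfolds to an Euler product, whose unramified part is $L^S(1+s,\tau,\mathrm{As})/\zeta^S(2+2s)$. This does not vanish at $s=0$ \cite{Sha}. It has no pole there, since the left side is finite for $g=1$. So the average is $C\prod_{q\in S}b_q(g_q)$, with $C\neq0$. Subtracting the values at $g=1$ and $g=w$ cancels the means, and we obtain
$$\int_{\Q^\times\backslash\A^\times}\phi(\diag(u,1))\,d^\times u=C\Big(\prod_{q\in S}b_q(1)-\prod_{q\in S}b_q(w)\Big)=C .$$

Thus $t\mapsto\int\phi(\diag(ut,1))\,d^\times u$ is a nonzero function on the profinite group $\A_\K^\times/\K^\times\A^\times\C^\times$. Its Fourier coefficient at $\chi$ is the Hecke integral, which is $L(\half,\tau\otimes\chi)$ times a product of local factors. At a non-split prime, the local factor vanishes unless $\chi_q=1$. Any $\chi$ with nonzero coefficient has the required properties.
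\end{proof}

\subsection{Construction of the approximating sequence}\label{sequence}

Fix $\chi$ as in Proposition \ref{twist}, and enlarge $S$ so that $\chi$ is unramified outside it. The automorphic induction of $\tau$ to $\GL_4/\Q$ is cuspidal, tempered and of symplectic type. We choose a member $\pi^{\mathrm{Sg}}$ of its packet on $\PGSp_4$ as follows. At infinity we take the holomorphic representation of weight two \cite{Mok14}. At split primes and outside $S$, we take the generic member. At a non-split $q\in S$, we take the member on which $I_{q,1}\neq0$. This member exists because $\phi\otimes\eta\simeq\phi$, so that the sign in Section \ref{bessel} is $\varepsilon(\phi)^2=1$. By (A1), $\pi^{\mathrm{Sg}}$ is cuspidal automorphic.

The form $I_\infty(v,dv)$ is nonzero on the lowest weight vector $v$. Indeed, a holomorphic cusp form has a nonzero Fourier coefficient, so it has a nonzero Bessel period for some imaginary quadratic field and some finite order character. We apply \eqref{FM} to that period. Changing the field amounts to a real Levi translation, which multiplies the Bessel function of $v$ by a nonzero number.

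Choose a small neat level at $S$, normalized by $d$. Let $h$ and $h'$ be the products, over the split $q\in S$, of the operators $h$ and $dh'd$ from Lemma \ref{split}. By \eqref{FM}, there are holomorphic forms $F_0,F_0'\in\pi^{\mathrm{Sg}}$ of this level such that $F=hF_0$ and $F'=h'F_0'$ satisfy
\begin{equation}\label{start}
\cB_\chi(F)\,\cB_{\chi^{-1}}(F')\neq0 .
\end{equation}

None of these choices involves $p$. We now take $p_0\ge5$ so large that every $p>p_0$ satisfies the following.
\begin{itemize}
\item[(P1)] $p\notin S$, and $p\nmid q-1$ for $q\in S$.
\item[(P2)] $G_{\K(\zeta_p)}$ acts on $E[p]\times E^c[p]$ through the whole of $\SL_2(\mathbb F_p)^2$.
\item[(P3)] $H^0(\Q_q,\mathrm{ad}\,\bar V(1))=0$ for $q\in S$.
\end{itemize}
Condition (P2) holds for large $p$ by Serre's theorem on products of elliptic curves \cite[\S6]{Ser72} and Faltings's isogeny theorem. For (P3), pass to an extension over which both curves have good or split multiplicative reduction. We need $\mathrm{Hom}(E_1[p],E_2[p](1))=0$ for $E_i\in\{E,E^c\}$. If one curve has good reduction, the two Frobenius polynomials are coprime in characteristic zero, and so modulo large $p$. If both are Tate curves and $p$ is large, then the socle of $E_2[p](1)$ is $\bar\epsilon^2$, which is not a constituent of $E_1[p]$.

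\begin{proposition}\label{deform}
Let $p>p_0$ be split and satisfy \eqref{generic}. There are an approximating sequence $(\Pi_m)$ and holomorphic forms $F_{0,m},F'_{0,m}$ of weight $k_m$ in the corresponding packets on $\PGSp_4$, of the same level as $F_0,F_0'$, such that
$$F_{0,m}^{\alpha_m}\to F_0^\alpha,\qquad (F'_{0,m})^{\alpha_m}\to(F_0')^{\alpha}$$
as $p$-adic modular forms.
\end{proposition}

\begin{proof}
The form $F_0^\alpha$ is the trace, over the Levi subgroup $\GL_2(\Z_p)$, of the ordinary form of Iwahori level attached to the ordering $(\alpha,\alpha')$. The same holds for $F_0'$. Let $M$ be the dual of the space of ordinary $p$-adic cusp forms of our tame level with trivial central character, localized at the maximal ideal of these forms. By \cite{Hid02,Pil} and (P1), it is finite free over the two-variable weight algebra $\Lambda$. Let $R$ be the ordinary $\GSp_4$-deformation ring of $\bar V$ with multiplier $\epsilon$, unramified outside $S\cup\{p\}$ and unrestricted at $S$. It acts on $M$.

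We claim that $M$ is free over $R$. We use the Taylor--Wiles method in the form given by Diamond \cite{Dia}. By (P3), the framed local ring at each $q\in S$ is formally smooth of relative dimension $10$. By \eqref{generic}, no root of $\GSp_4$ acts on $\bar V|_{G_{\Q_p}}$ trivially, and no positive root acts through $\bar\epsilon$. So the framed ordinary ring is formally smooth over $\Lambda$, of relative dimension $14$.

By (P2), the image of $G_{\Q(\zeta_p)}$ is $\SL_2(\mathbb F_p)\wr\Z/2$, which is enormous \cite[\S7.5]{BCGP1}. Hence, for some $r$ and every $n$, there is a set $Q$ of $r$ Taylor--Wiles primes congruent to $1$ modulo $p^n$ such that the framed ring $R_Q^\square$ is generated over the local rings by $2r+|S|-4$ elements. The module $M_Q$ with level raised at $Q$ carries an action of $R_Q$, is free over $\Lambda[\Delta_Q]$, and has coinvariants $M$. For these statements see \cite[\S\S2.4, 4.6, 7.5--7.9]{BCGP1} and \cite[\S7]{BCGP2}. Their proofs concern only $Q$ and $p$, and they apply to any fixed neat level at $S$.

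Patching gives a module $M_\infty$ which is finite free over a power series ring over $\Lambda$ in $2r+11(|S|+1)-1$ variables. It is also a module over $R_\infty$, which is a power series ring over $\Lambda$ in $10|S|+14+(2r+|S|-4)$ variables. The two numbers agree. By the Auslander--Buchsbaum formula, $M_\infty$ is free over $R_\infty$. Hence $M$ is free over $R$, and $R$ is finite flat over $\Lambda$.

Let $z:R\to\cO$ be the point given by $V$. Choose $k_m$ as in (b). By flatness, after enlarging $\cO$ and passing to a subsequence, there are points $z_m\to z$ of parallel weight $k_m$. Each of our two forms is an $R$-linear map $M\to\cO$. By freeness it lifts to a map $M\to R$. Composing with $z_m$ gives eigenforms of weight $k_m$ that converge to it. They are classical for large $m$ \cite{Hid02,Pil}.

Their transfers to $\GL_4/\Q$ are cuspidal, because $\bar V$ is irreducible. The base changes $\Pi_m$ are cuspidal too. Otherwise regularity would make both summands conjugate self-dual, and we would get $E[p]\simeq E^c[p]$. They are unramified at $p$, because $\alpha'^2\ne1$ implies that no two Frobenius eigenvalues have ratio $p$ for large $m$. Taking the trace over $\GL_2(\Z_p)$ gives the $\alpha_m$-components of the required spherical forms.
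\end{proof}

\subsection{Construction of the $p$-adic theta lift}

Let $\pi_m$ and $\lambda_m\to\lambda$ be as in Lemma \ref{limit}. Let $\cV$ be the representation of $G(\A_f^p)$ generated by $\lambda$. Each $\lambda'\in\cV$ is the image of $\lambda$ under a Hecke operator. So it is the limit of functionals $\lambda'_m$ belonging to $\pi_m$.

Let $\lambda'$ be any ordinary functional of weight $j$, let $\Phi\in\cS(W(\A_f^p)^n)$, and let $\varphi$ be a compactly supported continuous function of weight $j$ on $W_p^n$. Put
$$a_\beta(\lambda',\Phi,\varphi)=\lambda'\Big(g\mapsto\sum_{x\in W^n,\ x^*x=\beta}\Phi(g^{-1}x)\,\varphi(g^{-1}x)\Big).$$
For $n=3$, define a formal $q$-expansion $\Theta(\lambda',\Phi)$ by
$$a_\beta(\Theta(\lambda',\Phi);h,A)=\big(\mathrm N\det A\cdot|\mathrm N\det A|_p\big)^2\,a_\beta\big(\lambda',\omega(h)\Phi,\varphi_j(\,\cdot\,A)\big).$$

\begin{proposition}\label{eigen}
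For $\lambda'\in\cV$, the series $\Theta(\lambda',\Phi)$ is an ordinary $p$-adic form of weight $(1,2,2;1,2,2)$. Both Siegel operators act on it by $\alpha\alpha'$. At the primes where the data are unramified, its Hecke eigenvalues are those of $V|_{G_\K}\oplus1\oplus\epsilon$.
\end{proposition}

\begin{proof}
For $j\ge0$, the polynomial $(X_{41}Y_{11})^j$ is pluriharmonic. So $\Theta(\lambda'_m,\Phi)$ is the highest weight component of a holomorphic theta lift of $\pi_m$, with Schwartz function $\Phi_p^0$ at $p$. Its weight is $(j_m+2,2,2;j_m+2,2,2)$. By the unramified theta correspondence, its parameter is $\Pi_m\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$. These forms converge to $\Theta(\lambda',\Phi)$, and (H1) applies.

By \eqref{Ut}, the operator $U_t$ replaces $\varphi_j(x)$ by $\mathbf 1[x^*x\text{ integral}]\sum_n\varphi_j(xnt)$. By Lemma \ref{test}, this function has the same image under $\flat$ as $u(t)\varphi_j$. By Lemma \ref{flat}, the two functions give the same coefficients. So $U_t$ acts by the unit $u(t)$. The Siegel eigenvalues follow from \eqref{mu}.
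\end{proof}

\subsection{Nonvanishing of the theta lift}

\begin{theorem}\label{nonvanishing}
There are $\lambda'\in\cV$ and $\Phi$ with $\Theta(\lambda',\Phi)\neq0$.
\end{theorem}

\begin{proof}
By Lemmas \ref{limit} and \ref{localtheta}(ii), there is a nonzero $\lambda'\in\cV$ whose level $K$ contains $T(\Q_q)$ for every non-split $q$. Suppose that $\Theta(\lambda',\Phi)=0$ for all $\Phi$.

\emph{Step 1: a measure on the flag variety.} Let $f$ be a continuous $\mu$-equivariant function on $G(\A_f)/K$ with compact support modulo $B$. Write $f=\xi^\flat$ and put
$$\tilde\lambda(f)=\lambda'\Big(\sum_{\gamma\in G(\Q)}\xi(\gamma\,\cdot\,)\Big).$$
This is well defined by Lemma \ref{flat}. It is bounded, nonzero and invariant under $G(\Q)$.

Regard $G(\Q_p)/B$ as the space of flags $F_1\subset F_2\subset F_3$ in $\Q_p^4$. Let $P$ be the span of $e_1,e_2,e_3$, and let $\mathrm{pr}$ be the projection to $P$ along $e_4$. Let $\Omega$ be the open set where $F_2\not\subset P$ and $e_4\notin F_2$. The map
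\begin{equation}\label{flags}
(F_i)\longmapsto\big((F_2\cap P\subset F_3\cap P),\ (\mathrm{pr}F_1\subset\mathrm{pr}F_2)\big)
\end{equation}
makes $\Omega$ a principal $T(\Q_p)$-bundle over the closed set of pairs of flags in $P$ for which the first line lies in the second plane. Indeed, that line and that plane determine $F_2$ up to $T(\Q_p)$, and then $F_1$ and $F_3$ are determined.

Let $f$ be a continuous $\mu$-equivariant function over $\Omega\times G(\A_f^p)/K$ which is invariant under $T(\A_f)$ and has compact support modulo $T(\A_f)\times B$. The group $T(\Q)$ acts properly on this set. So $f=\sum_{\gamma\in T(\Q)}f_0(\gamma\,\cdot\,)$ for some $f_0$ with compact support modulo $B$, and $\tilde\lambda_T(f)=\tilde\lambda(f_0)$ does not depend on $f_0$.

\emph{Step 2: $\tilde\lambda_T=0$.} The solutions of $x^*x=1_3$ form the orbit of $x_0=(e_1,e_2,e_3)$, whose stabilizer is $T$. If $A^*A$ is integral, Lemma \ref{test} gives
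$$0=a_{1_3}\big(\lambda',\Phi,\varphi_{-1}(\,\cdot\,A)\big)=\tilde\lambda_T\big(g\mapsto\Phi(g^{-1}x_0)\,\e(g^{-1}x_0A)\big)$$
for every $K$-invariant $\Phi$. Multiplying $A$ by a power of $p$ changes $\e$ by a constant, so the right side vanishes for all $A$.

The orbit of $x_0$ is closed. Hence $\Phi(g^{-1}x_0)$ is an arbitrary finitely supported function on $T(\A_f^p)\backslash G(\A_f^p)/K$. For $x=g^{-1}x_0$, the flags defined by $X_b$ and $Y_l$ are those in \eqref{flags}, the first in dual form. So $\e(g^{-1}x_0A)$ is unit-valued exactly over a certain compact open set of pairs of flags, and these sets cover as $A$ varies. Replacing $A$ by $Ant$ restricts this function, up to a constant, to the pieces of an arbitrarily fine partition. These functions therefore span a dense subspace of the $T(\Q_p)$-invariant $\mu$-equivariant functions over $\Omega$. Thus $\tilde\lambda_T=0$.

\emph{Step 3: restriction to $U(2)$.} Let $J=U(\K e_3+\K e_4)\supset T$, and put $K_J=K\cap J(\A_f^p)$. Let $\Omega'\subset\Omega$ be the Zariski open set where $F_2$ is transverse to both $\langle e_1,e_2\rangle$ and $\langle e_3,e_4\rangle$. Such planes are graphs of isomorphisms, so $J(\Q_p)$ permutes them simply transitively. Thus $\Omega'=J(\Q_p)\times\mathcal Z$, where $\mathcal Z$ is the compact set of flags with one fixed $F_2$.

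Fix a continuous $\mu$-equivariant function $\zeta$ over $\mathcal Z$. For $\phi\in C_c(J(\A_f)/K_J)$, extend $\phi\otimes\zeta$ to be right $K$-invariant, and by zero elsewhere. The rule
$$\nu\Big(\sum_{\gamma\in J(\Q)}\phi(\gamma\,\cdot\,)\Big)=\tilde\lambda(\phi\otimes\zeta)$$
defines a bounded measure $\nu$ on $J(\Q)\backslash J(\A_f)/K_J$. We extend it to smaller levels by averaging.

We can choose $\zeta$ so that $\nu\neq0$. Indeed, strong approximation gives $G(\A_f^p)=G(\Q)J(\A_f^p)K$. So $\tilde\lambda$ is nonzero over $G(\Q_p)\times gK$ for some $g\in J(\A_f^p)$. Its support there is stable under $SU(W)(\Q)\cap gKg^{-1}$, which is Zariski dense in $\SL_4$. The support therefore meets $\Omega'$.

A bounded $p$-adic measure on this space that is invariant under $\SL_2(\Z_p)$ is zero. So $\nu$ is nonzero on some infinite-dimensional irreducible $\sigma\subset C^\infty(J(\Q)\backslash J(\A_f))$.

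Let $T^0$ be the maximal compact subgroup of $T(\A_f^p)$, and put $\mathcal T=T(\Q)\backslash T(\A_f)/T^0$. Its torsion subgroup $\Delta$ is finite, and $\mathcal T/\Delta\simeq\Z_p$. Regard the finite order characters $\vartheta$ of $\mathcal T/\Delta$ as characters of $J$ through the determinant. If $f\in\sigma$ is $K_J$-fixed and $\nu(f)\ne0$, then $\vartheta\mapsto\nu(f\vartheta)$ is a nonzero Iwasawa function. Hence $\nu$ is nonzero on $\sigma\otimes\vartheta$ for all but finitely many $\vartheta$.

By Step 2, $\nu$ kills every Poincar\'e series $\sum_{\gamma\in T(\Q)\backslash J(\Q)}\phi(\gamma\,\cdot\,)$ with $\phi\in C_c^\infty(T(\A_f)\backslash J(\A_f))$. By multiplicity one, the span of these series contains every irreducible representation with a nonzero period over $T$. So, for all but finitely many $\vartheta$,
\begin{equation}\label{toric}
\int_{T(\Q)\backslash T(\A_f)}f(tg)\,\vartheta(t)\,dt=0\qquad(f\in\sigma,\ g\in J(\A_f)).
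\end{equation}

\emph{Step 4: contradiction.} There is a nonzero $f\in\sigma$ fixed by $T^0$. At non-split primes this holds because $K_J\supset T(\Q_q)$. At split primes it follows from the Kirillov model. By \eqref{toric}, for every $s$ in some open subgroup of $T(\Z_p)$,
\begin{equation}\label{relation}
\sum_{\delta\in\Delta}f(\delta tg)=\sum_{\delta\in\Delta}f(s\delta tg)\qquad(t\in T(\A_f),\ g\in\SL_2(\Q_p)).
\end{equation}
For $t'\in T(\A_f)$, the function $g\mapsto f(t'g)$ is left invariant under $t_p'^{-1}\Gamma t'_p$, where $\Gamma$ is a cocompact $p$-arithmetic subgroup of $J(\Q)\cap\SL_2(\Q_p)$.

An element of $T(\Q_p)$ that commensurates $\Gamma$ normalizes the rational Lie algebra. It acts on the off-diagonal entry by multiplication, so it lies in $T(\Q)$. Suppose that $\delta$ represents an element of $\Delta$ and that $\delta_p\in T(\Q)$. We may then assume $\delta_p=1$. A power of $\delta$ lies in $T(\Q)T^0$, and hence in $T^0$. So $\delta\in T^0$ and its class is trivial.

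It follows that, for $s$ outside a countable set, the $2|\Delta|$ lattices occurring in \eqref{relation} are pairwise incommensurable. By (R), each term of \eqref{relation} is constant in $g$. By strong approximation, $f$ is invariant under $\SL_2(\Q_p)$, and so $\sigma$ is one-dimensional. This is a contradiction.
\end{proof}

\subsection{Constant terms}

\begin{proposition}\label{noncuspidal}
If $\Sel_{p^\infty}(E/\K)$ is finite, then some $\Theta(\lambda',\Phi)$ with $\lambda'\in\cV$ is not cuspidal.
\end{proposition}

\begin{proof}
Suppose that all of them are cuspidal. Enlarge $S$ so that the forms with data unramified outside $S$ span a nonzero space $\mathcal A$. By Lemma \ref{limit} and Howe duality, the admissible representation $\mathcal A$ of $H_3(\Q_S)$ has a subquotient $\otimes_q\theta_3(\sigma_q)$, with each $\sigma_q$ as in Lemma \ref{localtheta}.

For $q\in S$, choose a small level containing $\cO_{\K,q}^\times$ with an Iwahori factorization for the parabolic with Levi subgroup $\K_q^\times\times H_2(\Q_q)$. For $v\mid q$, let $U_v$ be the normalized double coset operator of a uniformizer $\varpi_v$. These operators commute, and where they are invertible they act as the $\varpi_v$ do on the Jacquet module. By Lemma \ref{localtheta}(i), $\mathcal A$ contains an eigenform on which each $U_v$ acts by $|\varpi_v|^{-1/2}$.

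This form defines a point $z_0$ of the ordinary cuspidal Hecke algebra with the $U_v$ adjoined. Take a component through $z_0$. After replacing it by a finite normal cover, its pseudocharacter is the trace of $\rho=\oplus\rho_i$, with each $\rho_i$ absolutely irreducible over the function field. At $z_0$ the pseudocharacter is that of $V_pE\oplus V_pE^c\oplus1\oplus\epsilon$. Let $\xi_v$ be the unramified character with $\xi_v(\varpi_v)=U_v|\varpi_v|^{1/2}$, which is trivial at $z_0$. At a dense set of classical points, the following hold:
\begin{itemize}
\item[(1)] for $v$ above $S$, the character $\xi_v$ is a subrepresentation of $\rho$ at $v$;
\item[(2)] for $v\mid p$, there is a three-dimensional subrepresentation at $v$ with the determinant given in (H3).
\end{itemize}
To see (1), suppose that a character $\xi$ of $\K_v^\times$ occurs in the Jacquet module of a tempered representation. Then $\xi$ is the top of a segment of its parameter. This follows from \cite[Lemma 3.6]{MT} and the geometric lemma; see also \cite[\S3]{Mun}. The top of a segment is killed by monodromy, so (1) follows from (A2).

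There is a dense open set over which the $\rho_i$ are vector bundles with irreducible fibres. Conditions (1) and (2) are closed, so they hold everywhere on it. Choose a curve through $z_0$ that meets this set, normalize it, and complete at a point above $z_0$. After a finite extension, we obtain $\rho$ over a discrete valuation ring of residue characteristic zero. The reduction of every stable lattice satisfies (1) and (2).

Let $\rho_1$ be the summand whose reduction contains $1$. It is not a character. If it were, then at classical points it would be crystalline and pure of weight $-1$. The product of its restrictions to the inertia groups at $\p$ and $\bar\p$ would then be $\epsilon$, and this fails at $z_0$.

The constituent $1$ has multiplicity one. So $\rho_1$ has a lattice whose reduction has $1$ as its only irreducible quotient, namely the lattice generated by the image of an idempotent lifting this constituent. Consequently, the reduction $\bar{\mathcal L}$ of a lattice in $\rho$ has a non-split quotient
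$$0\to V_0\to\mathcal E\to1\to0,\qquad V_0\in\{V_pE,\ V_pE^c,\ \epsilon\}.$$
It is unramified outside $S\cup\{p\}$.

Let $v$ lie above $S$. By (1), $\bar{\mathcal L}$ has a nonzero vector fixed by $G_{\K_v}$. None of $V_pE$, $V_pE^c$, $\epsilon$ has such a vector. So it maps onto $1$, and $\mathcal E$ splits at $v$.

Let $v\mid p$. The constituents of $\bar{\mathcal L}$ at $v$ are
$$u^{-1}\epsilon,\quad u'^{-1}\epsilon,\quad u,\quad u',\quad1,\quad\epsilon,$$
where $u,u'$ are the unramified characters given by $\alpha,\alpha'$. By Proposition \ref{eigen}, the subrepresentation in (2) has determinant $\epsilon^2(uu')^{\pm1}$. The numbers $\alpha,\alpha'$ have complex absolute value $\sqrt p$. Comparing absolute values, and then restrictions to inertia, shows that its constituents are $u^{-1}\epsilon$, $u'^{-1}\epsilon$ and $1$. Its image in $\mathcal E$ therefore maps onto $1$. This image meets $V_0$ inside the ordinary line if $V_0\ne\epsilon$, and trivially if $V_0=\epsilon$.

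In every case, $\mathcal E$ defines a nonzero class in $H^1_f(\K,V_0)$. But $H^1_f(\K,\epsilon)=\cO_\K^\times\otimes\Q_p=0$. The other two groups vanish because $\Sel_{p^\infty}(E^c/\K)\simeq\Sel_{p^\infty}(E/\K)$ is finite. This is a contradiction.
\end{proof}

\begin{theorem}\label{ratio}
Suppose that $\Sel_{p^\infty}(E/\K)$ is finite. Let $(\Pi_m)$ be an approximating sequence, and let $\chi$ be a split ring class character unramified outside $S$. After passing to a subsequence, $L^S(\half,\Pi_m)\ne0$, and the ratios $L^S(\half,\Pi_m\otimes\chi)/L^S(\half,\Pi_m)$ are bounded.
\end{theorem}

\begin{proof}
By Proposition \ref{noncuspidal} and (H1), some $\Theta(\lambda',\Phi)$ has a nonzero singular coefficient. Using $\GL_3(\K)$ and the Iwasawa decomposition, we may take it at $\beta=\diag(\beta',0)$ and $A\in\GL_3(\Z_p)^2$. Since $W$ is anisotropic, every $x$ with $x^*x=\beta$ has the form $(x',0)$. Put $\varphi'_j(x')=\varphi_j((x',0)A)$. We obtain $\Phi'\in\cS(W(\A_f^p)^2)$, which we may take to be a pure tensor, with
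\begin{equation}\label{constant}
a_{\beta'}(\lambda',\Phi',\varphi'_{-1})\neq0 .
\end{equation}

Let $\Sigma\supset S\cup\{p\}$ be a finite set outside which the data are unramified. The left side of \eqref{constant} is a $G(\A_f^p)$-invariant form in $(\lambda',\Phi')$. Apply Lemma \ref{localtheta}(iii) to a composition series, one prime at a time. After changing $\lambda'$ within $\cV$, we may assume that $\Phi'_q$ is elementary at every split $q\in\Sigma$ other than $p$.

The number $a_{\beta'}(\lambda'_m,\Phi',\varphi'_{j_m})$ is a Fourier coefficient of a holomorphic theta lift of $\pi_m$ to $H_2$. It converges to \eqref{constant}, so this lift is nonzero for large $m$. Let $\lambda_m'\tilde\chi$ be the functional $F\mapsto\lambda'_m(F\tilde\chi)$. By Proposition \ref{rallis}(i) and Lemma \ref{gamma},
$$a_{\beta'}(\lambda'_m\tilde\chi,\Phi',\varphi'_{j_m})=\zeta\,c_{p,m}\,r^\Sigma(\pi_m,\chi)\,a_{\beta'}(\lambda'_m,\Phi',\varphi'_{j_m}),$$
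where $\zeta$ is a root of unity. The left side is bounded, since the functionals and the test functions are bounded. Hence $r^\Sigma(\pi_m,\chi)$ is bounded. By \eqref{euler}, this remains true when $\Sigma$ is enlarged.

The representation $\bar\pi_m$ is also in the packet of $\Pi_m$, because $\Pi_m$ is self-dual. So the same argument bounds $r^\Sigma(\bar\pi_m,\chi^{-1})$ along a further subsequence. The theorem now follows from Proposition \ref{rallis}(ii) and \eqref{euler}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first prove (i). Take $\chi$, $F$, $F'$ as in Section \ref{sequence}, and take the sequence given by Proposition \ref{deform}. Put $F_m=hF_{0,m}$ and $F'_m=h'F'_{0,m}$.

By Section \ref{bessel}, at most one member of each packet can have nonzero Bessel periods, and it is the same member for $\chi$, $\chi^{-1}$ and $1$. We apply \eqref{FM} to the components of $F_m,F_m'$ in that member. The local integrals for $\chi$ and for $1$ agree. At non-split places this is because $\chi$ is trivial, and at split primes it is Lemma \ref{split}. Hence
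$$\cB_\chi(F_m)\,\cB_{\chi^{-1}}(F'_m)\,L^S(\half,\Pi_m)=\cB_1(F_m)\,\cB_1(F_m')\,L^S(\half,\Pi_m\otimes\chi).$$
By Theorem \ref{ratio}, there is a constant $C$ such that, along a subsequence,
$$|\cB_\chi(F_m)\,\cB_{\chi^{-1}}(F'_m)|_p\le C\,|\cB_1(F_m)\,\cB_1(F_m')|_p .$$

The factor in \eqref{stab} tends to $1$ as $k_m\to\infty$. The periods of the $\alpha_m$-components are finite sums of $q$-expansion coefficients, so they converge. In the limit,
$$|\cB_\chi(F^\alpha)\,\cB_{\chi^{-1}}(F'^\alpha)|_p\le C\,|\cB_1(F^\alpha)\,\cB_1(F'^\alpha)|_p .$$
In weight two the factor in \eqref{stab} is finite and nonzero, because the Hecke roots are distinct and $\alpha$ is not a root of unity. So the left side is nonzero by \eqref{start}. Therefore $\cB_1(F)\cB_1(F')\ne0$. By \eqref{FM}, $L(\half,\Pi)=L(E/\K,1)^2$ is nonzero. This proves (i).

For (ii), suppose that $p>16$ does not satisfy \eqref{generic}. By the Hasse bound, one of the following holds: $a$ or $a'$ lies in $\{0,\pm1\}$, or $a=a'$, or $aa'=1+ip$ with $|i|\le4$. For a fixed prime $q$, the image of $G_\K$ on $V_qE\oplus V_qE^c$ is open in $\{(g,g'):\det g=\det g'\}$ \cite[\S6]{Ser72}. Each of these finitely many equations, with $p=\det g$, defines a closed subset of measure zero in the image. So these primes have density zero \cite{Ser81}.

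Under the hypotheses of (iii), $\Sel_{p^\infty}(E/\K)$ is finite for every $p$. So (iii) follows from (i) and (ii). \qed

\end{document}
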